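# The Debarre–Hulek–Spandaw conjecture and abelian varieties of minimal degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a general complex abelian variety of dimension $g\ge3$ with a polarization of type $(1,\dots,1,d)$ is embedded by that polarization if and only if $d\ge 2g+3$. The previous sufficient condition was $d>2^g$. More generally, we prove the 1994 conjecture of Debarre, Hulek and Spandaw on the ramification and double loci for every $d\ne 2g+2$. Iyer had shown that it fails for $d=2g+2$. It follows that the minimal degree of a $g$-dimensional abelian variety in projective space is $(2g+3)\,g!$.

## 1. Introduction

Let $(A,L)$ be a general polarized complex abelian variety of dimension $g\ge3$ and type $(1,\dots,1,d)$. For $d>g$ the system $|L|$ has no base points [DHS, Prop. 2], so it defines a finite morphism $\phi\colon A\to\mathbb P^{d-1}$. Let $\operatorname{Ram}\phi$ be the locus where $d\phi$ is not injective, and put
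$$\operatorname{Dbl}\phi=\operatorname{Ram}\phi\ \cup\ \{x:\phi(x)=\phi(y)\text{ for some }y\ne x\}.$$
Both sets are closed, and $\phi$ embeds the complement of $\operatorname{Dbl}\phi$. A set of negative dimension is understood to be empty.

### Previous results

* Debarre, Hulek and Spandaw proved the lower bounds
$$\dim\operatorname{Ram}\phi\ge 2g-d\quad(d\le 2g),\qquad \dim\operatorname{Dbl}\phi\ge 2g+1-d\quad(d\le 2g+1)\tag{1}$$
[DHS, Thm. 1]. They conjectured that $2g-d$ and $2g+1-d$ are the true dimensions for all $d>g$ [DHS, Conj. 4]. They proved that $\phi$ is birational onto its image for $d\ge g+2$, and that $L$ is very ample for $d>2^g$ [DHS, Prop. 6, Cor. 25].
* By Barth and Van de Ven [Ba, VdV], no abelian variety of dimension $g\geq 3$ embeds in $\mathbb P^{2g}$. Iyer [Iy, Thm. 1.3] showed that $L$ is not very ample for $d=2g+2$ either, so the conjecture fails for that value.
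* Ito [It] proved projective normality for $d\ge 2^{g+1}-1$.

To my knowledge, the bound $d>2^g$ for very ampleness has not been improved.

### New results

**Theorem A.** *Let $g\ge3$ and $d>g$, and let $(A,L)$ be general of type $(1,\dots,1,d)$.*

1. *$\operatorname{Ram}\phi$ has dimension $2g-d$. In particular, $\phi$ is unramified for $d\ge2g+1$.*
2. *$\operatorname{Dbl}\phi$ has dimension $2g+1-d$ for $d\le 2g+1$, is finite and nonempty for $d=2g+2$, and is empty for $d\ge 2g+3$.*

*Thus $L$ is very ample if and only if $d\ge2g+3$, and Iyer's counterexample is the only exception to the conjecture.*

**Corollary B.** *For $g\ge3$, the smallest degree of a $g$-dimensional complex abelian variety embedded in a projective space is $(2g+3)\,g!$.*

**Corollary C.** *For $g\ge3$ and $d_g\ge 2g+3$, the polarization of a general abelian variety of type $(d_1,\dots,d_g)$ is very ample.*

### Method and credit

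The strategy has a parallel in the work of Chirvasitu, Kanda and Smith on Feigin–Odesskii algebras [CKS, §4]. They study polarizations of type $(1,\dots,1,n)$ on a power $E^g$ of an elliptic curve, and show that the associated map is a quotient by a product of symmetric groups followed by an embedding. They separate points and tangent vectors using divisors that split into translates of abelian subvarieties. They then remove one elliptic factor at a time, in an induction over an enlarged class of such divisors. Their very ample examples have $n$ exponential in $g$.

We carry out an induction of this kind on the cyclic covers of $E_1\times\dots\times E_g$ used in [BLR] and [DHS, Prop. 2]. Giving the factors independent moduli destroys the symmetric group. It also lets us remove a factor by making it a Tate curve. The new ingredient is a class of *even configurations* that is preserved by this operation. Removing a factor costs only two equations, except for one step that may cost four. This gives the threshold $2g+3$.

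## 2. Reduction to products of elliptic curves

Fix $d\ge4$ and consider the circle $\mathbb S=\mathbb R/d\mathbb Z\supset\mathbb Z/d$. An *interval* is a nonempty closed connected subset of $\mathbb S$.

### Configurations

Let $\Phi\subset\mathbb Z/d$. The integer points outside $\Phi$ cut $\mathbb S$ into $d-|\Phi|$ closed arcs, called *$\Phi$-arcs*. We write an arc as $e=[a,b]$ with integers $a<b$, and put $|e|=b-a$.

A *configuration* $(\Phi,J)$ consists of $\Phi$ and a set $J$ of $\Phi$-arcs. Its *weight* is
$$w=|\Phi|+|J|.$$
If $J\ne\emptyset$, a *gap* is a maximal run of consecutive $\Phi$-arcs not in $J$, and its *size* is the number of arcs in the run. The sizes of the gaps add up to $d-w$. The configuration is **even** if $J=\emptyset$ or if every gap has even size.

For an interval $I$, let $J^I$ be the set of arcs of $J$ disjoint from $I$.

Let $R_J$ be the group of step functions $c=\sum_{e\in J}c_e1_e$ with $c_e\in\mathbb Z$ and $\sum c_e|e|=0$. Values at integer points are ignored. If $J\neq\emptyset$, then $R_J$ has rank $|J|-1$.

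Let $E$ be an elliptic curve with a point $p$ of order $d$. For $c\in R_J$, the divisor
$$\sum_{e=[a,b]}c_e\big((bp)-(ap)\big)$$
is principal. Let $f_c$ be a function with this divisor. The divisor records the jumps of $c$, so it depends only on the step function and is nonzero when $c\ne0$. The map $c\mapsto\omega_c=d\log f_c$ is additive. Taking residues shows that it remains injective after extension of scalars.

### Solutions

Let $B=E_1\times\dots\times E_n$, where each $E_i$ carries a point $p_i$ of order $d$. Put
$$F_c(x)=\prod_i f_{c,i}(x_i),$$
where $f_{c,i}$ is the function $f_c$ on $E_i$.

Let $\widehat B$ be the blow-up of $B\times B$ along the diagonal. Its points are of two kinds:

* *pairs* $(x,y)$ with $x\ne y$, whose *coordinates* are the $x_i$ and $y_i$;
* *directions* $(x,[\xi])$ with $0\ne\xi\in T_xB$, whose *coordinates* are the $x_i$.

A coordinate equal to $jp_i$ is called *marked*, with *label* $j$. Let $\Phi(z)$ be the set of labels of $z\in\widehat B$. Clearly
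$$\dim\{\text{pairs with }|\Phi(z)|\ge k\}\le 2n-k,\qquad \dim\{\text{directions with }|\Phi(z)|\ge k\}\le 2n-1-k.\tag{2}$$

We say that $z$ **solves** $(\Phi,J)$ if $\Phi(z)=\Phi$ and, for all $c\in R_J$,
$$F_c(x)=F_c(y)\quad\text{(for a pair)},\qquad (d\log F_c)(\xi)=0\quad\text{(for a direction)}.$$
These equations make sense because no label is an endpoint of a $\Phi$-arc.

**Theorem 1.** *Let $(E_1,p_1),\dots,(E_n,p_n)$ be general, and let $(\Phi,J)$ be an even configuration of weight $w$.*

* *(a) If it is solved by an $m$-dimensional set of directions, with $m\ge0$, then $m+w\le 2n$.*
* *(b) If it is solved by a pair, then $w\le 2n+2$.*
* *(c) If it is solved by an $m$-dimensional set of pairs, with $m\ge1$, then $m+w\le 2n+1$.*

The proof occupies §§3–7. Very ampleness needs only (a) and (b).

### Proof of Theorem A from Theorem 1

The lower bounds are (1) and Iyer's theorem. The pairs and directions contracted by $\phi$ form a closed subset of $\widehat A$, also in families. Hence the dimensions of $\operatorname{Ram}\phi$ and $\operatorname{Dbl}\phi$ are upper semicontinuous on the locus where $|L|$ has no base points. The moduli space is irreducible, so it suffices to give one example satisfying the upper bounds.

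Take $B$ as in Theorem 1 with $n=g$. For $j\in\mathbb Z/d$, put
$$\Theta_j=\sum_i\{x_i=jp_i\}.$$
Then $M=\mathcal O(\Theta_0)$ is a principal polarization, $P=\mathcal O(\Theta_1-\Theta_0)$ has order $d$, and $\mathcal O(\Theta_j)\cong M\otimes P^j$.

Let $\pi\colon A\to B$ be the cyclic isogeny of degree $d$ defined by $P$. Then $L=\pi^*M$ has type $(1,\dots,1,d)$. The space $H^0(L)=\bigoplus_jH^0(M\otimes P^j)$ has a basis $(\sigma_j)$ with $\operatorname{div}\sigma_j=\pi^*\Theta_j$. An element $\zeta$ of the deck group $\mu_d$ multiplies $\sigma_j$ by $\zeta^j$.

At a point $\tilde x$ over $x$, the section $\sigma_j$ vanishes exactly when $j$ is a label of $x$. Since $d>g$, there are no base points. Comparing divisors shows that $\pi^*F_c$ is a constant multiple of $\prod_e(\sigma_b/\sigma_a)^{c_e}$.

Consequently, a tangent vector killed by $d\phi$ gives a direction solving $(\Phi,J)$, where $\Phi$ is its set of labels and $J$ consists of *all* $\Phi$-arcs. Likewise, an equality $\phi(\tilde x)=\phi(\tilde y)$ with $x\ne y$ gives a pair solving such a configuration. This configuration has no gaps, so it is even, of weight $d$. Theorem 1 gives the required bounds for these two loci.

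It remains to consider $\phi(\tilde x)=\phi(\zeta\tilde x)$ with $\zeta\ne1$. In that case no two consecutive $\sigma_j$ are both nonzero at $\tilde x$, so $x$ has at least $d/2$ labels. This locus is empty if $d>2g$. Otherwise its dimension is at most $g-d/2\le 2g-d$. ∎

## 3. Two operations on even configurations

**Lemma 2.** *Let $(\Phi,J)$ be even of weight $w$, and let $\Phi\subset\Phi_1$. There is an even configuration $(\Phi_1,J_1)$ of weight at least $w$ with $R_{J_1}\subset R_J$.*

*Proof.* It suffices to add one point $a$ to $\Phi$. If $|J|\le1$, take $J_1=\emptyset$. Otherwise, the two $\Phi$-arcs meeting at $a$ merge into one arc.

* If both belong to $J$, replace them by their union. The gaps do not change.
* If exactly one belongs to $J$, discard it. The gap next to $a$ keeps its size, apart from possibly fusing with another even gap.
* If neither belongs to $J$, the size of their gap drops by one. Discard an arc of $J$ adjacent to this gap. This restores evenness.

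In each case $|J|$ drops by one and $R_{J_1}\subset R_J$. ∎

**Lemma 3.** *Let $(\Phi,J)$ be even of weight $w$. Let $I$ be an interval, and let $\Phi'\subset\Phi$ satisfy $\Phi\setminus\Phi'\subset I$. Suppose that, for an integer $N$,*
$$|\Phi\setminus\Phi'|+|J\setminus J^I|\le 2N.$$
*Then there is an even configuration $(\Phi',J')$ of weight at least $w-2N$ with $J'\subset J^I$.*

*Proof.* The arcs of $J^I$ are $\Phi'$-arcs. If $J^I=\emptyset$, we are done. Otherwise $I$ lies in one gap of $(\Phi',J^I)$, and all the other gaps are gaps of $(\Phi,J)$. The size of the gap containing $I$ therefore has the same parity as the loss of weight. If that loss is even, take $J'=J^I$. If it is odd, discard one more arc adjacent to this gap. ∎

## 4. Directions with all coordinates marked

We use the theta function
$$\theta(z)=\prod_{i\ge0}(1-q^iz)(1-q^{i+1}/z),\qquad \theta(qz)=-z^{-1}\theta(z).$$

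**Lemma 4.** *Theorem 1(a) holds for sets of directions all of whose coordinates are marked.*

*Proof.* By (2) we may assume $J\ne\emptyset$. We may also fix the labels, so that $x_i=a_ip_i$ and $\Phi=\{a_1,\dots,a_n\}$.

Evaluating $\omega_c$ on a nonzero tangent vector at $a_ip_i\in E_i$ gives a linear form $\ell_i$ on $R_J\otimes\mathbb C$. The equations say that $\sum\xi_i\ell_i=0$.

Suppose first that, for general curves, some $\xi_i$ vanishes on all solutions. Forget that factor and apply Lemma 3 with $I=\{a_i\}$. The weight drops by at most two, and we conclude by induction on $n$.

We may thus assume that for general curves there is a solution with all $\xi_i\ne0$. Let $W$ be the span of the $\ell_i$, and let $\delta=\dim W^\perp$. We may take $m=n-1-\dim W$. Then
$$\delta=|J|+m-n,\qquad m+w=n+\delta+|\Phi|.\tag{3}$$
If $\delta=0$, we are done because $|\Phi|\le n$. Assume $\delta>0$.

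*Claim: every $c\in W^\perp$ is odd under reflection in every $a\in\Phi$.*

Say $a=a_i$, and rotate the circle so that $a=0$. Vary $(E_i,p_i)$ while keeping the other curves fixed. With finitely many exceptions, $\ell_i$ remains in the span of the other forms, hence in the original space $W$. So $\omega_c$ vanishes at the origin for all but finitely many $(E,p)$.

Take $E=\mathbb C^*/q^{\mathbb Z}$ and $p=\zeta=e^{2\pi i/d}$. Let $r_j=c(j-)-c(j+)$, and note that $r_0=0$. We have $\omega_c=\sum_j r_j\,d\log\theta(u\zeta^{-j})$. Its value on $u\,\partial_u$ at $u=1$ is
$$\text{constant}+\sum_{k\ge1}\frac{q^k}{1-q^k}\sum_jr_j(\zeta^{jk}-\zeta^{-jk}).$$
This vanishes identically in $q$, so every inner sum is zero. Fourier inversion gives $r_j=r_{-j}$. Hence $c(\alpha)+c(-\alpha)$ is constant on $\mathbb S$. The constant is zero because $c$ has integral zero. This proves the claim.

Let $J_0\subset J$ be the nonempty set of arcs on which some $c\in W^\perp$ is nonzero. By the claim, every $c\in W^\perp$ vanishes on any $\Phi$-arc containing a point of $\Phi$. So the arcs of $J_0$ have length one. Reflection in $a\in\Phi$ permutes them and fixes none of them. Therefore $|J_0|\ge2\delta$.

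This symmetry also shows that each $a\in\Phi$ is the midpoint of the gap of $(\Phi,J_0)$ containing it. That gap is thus of the form $(a-l,a+l)$, and it contains no other point of $\Phi$. Its size is the odd number $2l-1$. Since $(\Phi,J)$ is even, the gap must contain an arc of $J$. Hence
$$|J|\ge |J_0|+|\Phi|\ge2\delta+|\Phi|.$$
By (3), $\delta+|\Phi|\le|J|-\delta=n-m\le n$, and so $m+w\le2n$. ∎

## 5. Estimates on the Tate curve

Let $K$ be the algebraically closed field of Puiseux series in $t$ over $\mathbb C$, with valuation $v(t)=1$. Let $\mathfrak m$ be the maximal ideal of its valuation ring. In this section
$$q=t^d,\qquad E=K^*/q^{\mathbb Z},\qquad p=t;$$
see [Si, Ch. V]. Each series below converges in a finite extension of $\mathbb C((t))$.

For $e=[a,b]$, put
$$h_e(u)=\theta(t^b/u)/\theta(t^a/u).$$
Shifting $a$ and $b$ by $d$ multiplies $h_e$ by a constant. Also $h_e(qu)=t^{|e|}h_e(u)$. We may therefore take $f_c=\prod_e h_e^{c_e}$.

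For $0<v(z)<d$ we have
$$\log\theta(z)=-\sum_{k\ge1}\frac{z^k+(q/z)^k}{k(1-q^k)}.$$
Thus, if $v(u)<a<b<v(u)+d$,
$$\log h_e(u)=\sum_{k\ge1}\frac{\gamma_k}{k}\Big((t^a/u)^k-(t^{d-b}u)^k\Big),\qquad \gamma_k=\frac{1-t^{k|e|}}{1-q^k}\in1+\mathfrak m.\tag{4}$$

Let $\epsilon\colon R_J\to K$ be additive and let $J'\subset J$. We call $\epsilon$ **negligible on $J'$** if either $J'=\emptyset$, or there is $c_0\in R_J$ with
$$v(\epsilon(c))>v(\epsilon(c_0))\quad\text{for all }c\in R_{J'}.$$
In the second case $\epsilon\ne0$.

We will use the following criterion. Suppose that $\epsilon(c)=\sum c_e\epsilon_e$, and that some $e\in J$ satisfies $v(\epsilon_e)<v(\epsilon_{e'})$ for all $e'\in J'$. Then $\epsilon$ is negligible on $J'$: take $c_0=|e'|1_e-|e|1_{e'}$ for any $e'\in J'$.

**Lemma 5.** *Let $I=[s,s']$ with $s\le s'<s+d$. Let $J$ be a nonempty set of $\Phi$-arcs, each of the form $e=[a,b]$ with $s'<a<b<s+d$. Suppose that*
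$$v(\epsilon_e)\ge\rho(e):=\min(a-s',\,s+d-b),$$
*with equality whenever the two numbers in the minimum differ. Then there is an interval $I'\supset I$ such that:*

* *$I'$ meets at most two arcs of $J$, and it meets two only if $s+s'\in\mathbb Z$;*
* *the map $c\mapsto\sum c_e\epsilon_e$ is negligible on $J^{I'}$.*

*Proof.* The number $\rho(e)$ is the distance from $e$ to $I$. Let $\rho$ be its minimum, and let $I'$ be the closed $\rho$-neighbourhood of $I$. Only the first arc $[a,b]$ and the last arc $[a',b']$ can meet $I'$. If they are distinct and both meet it, then $a-s'=s+d-b'$, so $s+s'\in\mathbb Z$.

Suppose $J^{I'}\ne\emptyset$, and choose $e$ with $\rho(e)=\rho$. The two numbers defining $\rho(e)$ differ, since otherwise any other arc would be closer to $I$. So $v(\epsilon_e)=\rho<v(\epsilon_{e'})$ for all $e'\in J^{I'}$, and the criterion applies. ∎

For an unmarked point $x\in E$, let $\ell_x(c)$ be the value of $\omega_c$ on $u\,\partial_u$ at $x$.

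**Lemma 6.** *Let $(\Phi,J)$ be a configuration and let $x\in E$ be unmarked. There is an interval $I$, meeting at most two arcs of $J$, such that $\ell_x$ is negligible on $J^I$. In particular, $\ell_x\ne0$ if $|J|\ge3$.*

*Proof.* If $|J|\le2$, take $I=\mathbb S$. Otherwise, lift $x$ to $K^*$ and put $s=v(x)$. Let $G(j)$ be the value of $u\,\partial_u\log\theta(t^j/u)$ at $u=x$. Then $\ell_x(c)=\sum c_e\epsilon_e$, where $\epsilon_e=G(b)-G(a)$.

For $s<a<b<s+d$, formula (4) gives
$$\epsilon_e=-\sum_{k\ge1}\gamma_k\Big((t^a/x)^k+(t^{d-b}x)^k\Big)\in\mathfrak m.$$
If no arc of $J$ contains $s$, apply Lemma 5 with $s'=s$.

Otherwise take $I=\{s\}$. By the criterion, it suffices to show that $v(\epsilon_e)\le0$ for an arc $e$ containing $s$. We have $G(j+d)=G(j)+1$, and $G(j)\in\mathfrak m$ for $s<j<s+d$. If $s\in\mathbb Z$, then
$$G(s)\equiv z/(1-z)\pmod{\mathfrak m},$$
where $z=t^s/x$ is a unit different from $1$.

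Hence $\epsilon_e$ is congruent modulo $\mathfrak m$ to $1$, $-z/(1-z)$ or $1/(1-z)$, according as $s$ is an interior, initial or terminal point of $e$. All three have valuation at most zero. ∎

**Lemma 7.** *Let $(\Phi,J)$ be a configuration with $|J|\ge3$. Let $x\ne y$ be points of $E$, of which $\mu\in\{0,1,2\}$ are marked, with labels in $\Phi$. Suppose that $\lambda(c)=f_c(x)/f_c(y)$ has valuation zero for all $c\in R_J$. Then there are intervals $I\subset I'$, containing the labels of $x$ and $y$, such that:*

1. *$\mu+|J\setminus J^I|\le2$, and $\lambda(c)\in1+\mathfrak m$ for all $c\in R_{J^I}$;*
2. *$\mu+|J\setminus J^{I'}|\le4$, and $\log\lambda\colon R_{J^I}\to K$ is negligible on $J^{I'}$;*
3. *if $v(x)$ or $v(y)$ is not in $\frac12\mathbb Z$, then $\mu+|J\setminus J^{I'}|\le2$.*

*Proof.* Choose lifts to $K^*$ with valuations $s=v(x)$ and $s'=v(y)$ satisfying $s\le s'<s+d$.

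*Step 1: if $s<s'$, then all arcs of $J$ lie in $[s,s']$, or all lie in $[s',s+d]$.*

At an endpoint $j$ of an arc, put
$$H(j)=v\big(\theta(t^j/x)/\theta(t^j/y)\big).$$
The hypothesis says that the slope $(H(b)-H(a))/|e|$ is the same for all $e\in J$.

Let $T$ be the continuous function with $T(0)=0$ and slope $-k$ on $[kd,(k+1)d]$ for each $k\in\mathbb Z$. The product formula gives $v(\theta(z))\ge T(v(z))$, with equality if $v(z)\notin d\mathbb Z$. The function
$$H_0(\alpha)=T(\alpha-s)-T(\alpha-s')$$
has $d$-periodic slope, equal to $-1$ on $[s,s']$ and to $0$ on $[s',s+d]$. With congruences taken modulo $d$,
$$H(j)\ge H_0(j)\ \text{ if }j\equiv s,\qquad H(j)\le H_0(j)\ \text{ if }j\equiv s',\qquad H(j)=H_0(j)\ \text{ otherwise.}$$

At most two arcs contain $s$ or $s'$ in their interior. So some arc $e_0$ lies in one of the two intervals. Replacing $(x,y)$ by $(y,qx)$ if necessary, assume $e_0\subset[s',s+d]$. The common slope is then nonnegative.

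Suppose an arc $[a,b]$ of $J$ is not contained in $[s',s+d]$ on the circle. Then $H_0(b)<H_0(a)$, whereas $H(b)\ge H(a)$. This forces $b\equiv s$ or $a\equiv s'$. In either case the arc contains all of $[s',s+d]$, and so overlaps $e_0$. This contradiction proves Step 1.

*Step 2: the interval $I$.*

Put $I=[s,s']$, normalized as above if $s<s'$, and let $N=\mu+|J\setminus J^I|$.

* If $s<s'$, each of $s,s'$ contributes at most one to $N$: it may be a label or the endpoint of one arc, but not both. It contributes nothing unless it is an integer.
* If $s=s'\in\Phi$, then $\mu\le1$ because $x\ne y$, and at most one arc meets $I$.
* If $s=s'\notin\Phi$, then $\mu=0$ and at most two arcs meet $I$. At most one does if $s\notin\mathbb Z$.

Thus $N\le2$, and $N\le1$ unless $s$ and $s'$ are both integers. In particular $J^I\neq\emptyset$.

*Step 3: the remaining arcs.*

Write $e\in J^I$ as $[a,b]$ with $s'<a<b<s+d$. Then $h_e(x)$ and $h_e(y)$ lie in $1+\mathfrak m$, which completes the proof of assertion 1. By (4),
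$$\log\frac{h_e(x)}{h_e(y)}=\sum_{k\ge1}\frac{\gamma_k}{k}\big((y/x)^k-1\big)\Big((t^a/y)^k+(t^{d-b}x)^k\Big).$$
Since $v(y/x)\ge0$, these quantities satisfy the hypothesis of Lemma 5 after division by $y/x-1\neq0$. Applying that lemma to $J^I$ gives $I'$ and assertion 2.

Finally, suppose that $s$ or $s'$ is not in $\frac12\mathbb Z$. Then $N\le1$. If $I'$ meets two arcs of $J^I$, then $s+s'\in\mathbb Z$. In that case $s\ne s'$ and neither is an integer, so $N=0$. This proves assertion 3. ∎

The next lemma is needed only for Theorem 1(c).

**Lemma 8.** *Let $|J|\ge3$, and let $E^\circ$ be the complement in $E$ of the points $ap$ with $a$ an endpoint of an arc of $J$. The map*
$$(x,y)\mapsto\big(f_c(x)/f_c(y)\big)_{c\in R_J}$$
*has finite fibres on the complement of the diagonal in $E^\circ\times E^\circ$.*

*Proof.* Normalize the $f_c$ multiplicatively in $c$. They define a nonconstant map $\psi$ from $E^\circ$ to the torus $\operatorname{Hom}(R_J,K^*)$, which has dimension at least two. Let $C$ be the closure of the image. No nontrivial character is constant on $C$. Hence $C$ is not a coset of a subtorus, and its stabilizer is finite.

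Suppose that $\psi(x)=\tau\psi(y)$ for infinitely many pairs with $x\ne y$. Then $\tau C=C$, so $\tau^N=1$ for some $N\ge1$. It follows that the functions $f_c^N$ generate a proper subfield of $K(E)$. This subfield defines a map $\beta\colon E\to D$ of smooth projective curves, of degree $\nu\ge2$.

We show that $\beta$ is totally ramified at $ap$ for every endpoint $a$. Otherwise $\beta(ap)=\beta(z)$ for some $z\ne ap$. There are then positive numbers $\kappa,\kappa'$ with
$$\kappa\operatorname{ord}_{ap}f_c=\kappa'\operatorname{ord}_zf_c\quad\text{for all }c\in R_J.$$
Define $H$ on $\mathbb Z/d$ by $H(a)=\kappa$, $H(j)=-\kappa'$ if $jp=z$, and $H(j)=0$ otherwise. The displayed identity says that $H$ has the same slope across all arcs of $J$. This slope is nonzero, as one sees on an arc with endpoint $a$. But at most two arcs have positive slope and at most two have negative slope. This contradicts $|J|\ge3$.

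So $\beta$ is totally ramified at three or more points of $\langle p\rangle$. The Riemann–Hurwitz formula gives $D=\mathbb P^1$ and $3(\nu-1)\le2\nu$. If $\nu=2$, three points of a cyclic group differ by $2$-torsion, which is impossible. If $\nu=3$, then $\beta$ is a cyclic triple cover with three branch points, so $j(E)=0$. But the Tate curve has nonconstant $j$-invariant. ∎

## 6. Removing one factor

Call the $i$-th factor *trivial* for a pair if $x_i=y_i$, and for a direction if $\xi_i=0$.

Let $n\ge2$, let $E_1$ be the Tate curve of §5, and let $B'=E_2\times\dots\times E_n$ be defined over $\mathbb C$. Suppose $z\in\widehat B(K)$ has no trivial factor. Forgetting the first factor gives $z'\in\widehat{B'}(K)$. Since $\widehat{B'}$ is projective, $z'$ has a reduction $\bar z\in\widehat{B'}(\mathbb C)$.

**Proposition 9.** *Suppose that $z$ solves an even configuration of weight $w$.*

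*If $z$ is a direction and $x_1$ is unmarked, then $\bar z$ is a direction solving an even configuration of weight at least $w-2$.*

*If $z$ is a pair and $\mu$ of the coordinates $x_1,y_1$ are marked, then one of the following holds:*

* *(i) $w\le|\Phi(\bar z)|+\mu+2$.*
* *(ii) $\bar z$ is a pair solving an even configuration of weight at least $w-2$.*
* *(iii) $\bar z$ is a direction solving an even configuration of weight at least $w-4$. If $v(x_1)\notin\frac12\mathbb Z$, the weight is at least $w-2$.*

*Proof.* Let $(\Phi,J)$ be the configuration, and put $\Phi_1=\Phi\cup\Phi(\bar z)$. Take $J_1$ from Lemma 2. Marked coordinates stay marked under reduction, so $\Phi_1\setminus\Phi(\bar z)$ consists of labels of the first factor.

For $c\in R_{J_1}$, write $F_c=f_cF'_c$, where $F'_c$ is a function on $B'$ defined over $\mathbb C$. It is regular and nonzero at the points underlying $\bar z$.

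*Directions.* Write $\xi=(\xi_1,\xi')$, scaled so that $\xi'$ is integral with nonzero reduction $\bar\xi$. The equations give
$$\xi_1\ell_{x_1}(c)=-(d\log F'_c)(\xi')\qquad(c\in R_{J_1}).$$
The right side is integral. Choose $I$ by Lemma 6, applied to $J_1$. Negligibility shows that the left side lies in $\mathfrak m$ for $c\in R_{J_1^I}$. Thus $(d\log F'_c)(\bar\xi)=0$ for these $c$. Now apply Lemma 3 with $N=1$.

*Pairs.* If $|J_1|\le2$, then $w\le|\Phi_1|+2$, and (i) holds. Assume $|J_1|\ge3$. For $c\in R_{J_1}$,
$$\lambda(c):=f_c(x_1)/f_c(y_1)=F'_c(y')/F'_c(x')$$
is a unit. Choose $I\subset I'$ by Lemma 7, applied to $(\Phi_1,J_1)$.

If $\bar z=(\bar x,\bar y)$ is a pair, then $F'_c(\bar x)=F'_c(\bar y)$ for all $c\in R_{J_1^I}$. Lemma 3 with $\Phi'=\Phi(\bar z)$ and $N=1$ gives (ii).

Suppose instead that $\bar z=(\bar x,[\bar\xi])$ is a direction. In local parameters at $\bar x$, write $y'-x'=\varpi\xi'$, where $0\ne\varpi\in\mathfrak m$ and $\xi'$ is integral with reduction $\bar\xi$. Taylor expansion gives
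$$\varpi^{-1}\log\lambda(c)\equiv(d\log F'_c)(\bar\xi)\pmod{\mathfrak m}\qquad(c\in R_{J_1}).$$
In particular, the left side is integral. By negligibility it lies in $\mathfrak m$ for $c\in R_{J_1^{I'}}$. So $(d\log F'_c)(\bar\xi)=0$ for these $c$. Lemma 3, applied to $I'$ with $N=2$, gives (iii). When $v(x_1)\notin\frac12\mathbb Z$, assertion 3 of Lemma 7 allows $N=1$. ∎

## 7. Proof of Theorem 1

We use the following standard fact about specialization.

**(S)** *Let $X$ be a complex projective variety, and let $W\subset X_K$ be an irreducible constructible set of dimension $m$. The reductions of the points of $W$ lie in a closed set $W_0\subset X$ of pure dimension $m$, and they include a dense open subset of $W_0$.*

Indeed, the closure of $W$ is defined over some $\mathbb C((t^{1/N}))$. Let $W_0$ be the special fibre of its flat closure over $\mathbb C[[t^{1/N}]]$. Every closed point of $W_0$ lifts after a finite extension. The boundary of $W$ specializes into a set of smaller dimension.

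Let $Y=Y_1(d)$ be the irreducible fine moduli curve of elliptic curves with a point of order $d$. The *pattern* of a solution records whether it is a pair or a direction, which coordinates are marked and with which labels, and which factors are trivial.

For each configuration and pattern, the solutions form a scheme of finite type over $Y^n$. There are finitely many such schemes. Choose a dense open set $U_n\subset Y^n$ over which, for each scheme, the geometric fibres are all empty or all of the same dimension.

Fix an even configuration and a pattern with nonempty fibres of dimension $m$. We prove the relevant inequalities by induction on $n$. The argument includes the case $n=1$.

**Step 1: a trivial factor.** Suppose the $i$-th factor is trivial. Then $n\ge2$, and we forget that factor.

If $x_i$ is unmarked, we obtain a nonempty set of solutions of the same configuration, of dimension at least $m-1$. Induction gives (a), (b) and (c). For (c) with $m=1$, use (b) for $n-1$.

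If $x_i$ has label $a$, the dimension is unchanged. By Lemma 3 with $I=\{a\}$, we obtain solutions of an even configuration of weight at least $w-2$. Induction again applies.

From now on, no factor is trivial.

**Step 2: the elementary cases.** By Lemma 4, we may assume in (a) that some coordinate is unmarked. In (c) this is automatic, since $m\ge1$.

If $|J|\le2$, then (b) follows from $|\Phi|\le2n$. If $|J|\le1$, then (a) and (c) follow from (2).

Suppose $|J|=2$. The points of $\widehat B$ with the given pattern form an irreducible variety. The equation attached to $0\ne c\in R_J$ does not hold identically on it. To see this, vary one unmarked coordinate and note that $f_c$ and $\omega_c$ have poles. The bounds in (2) therefore improve by one, which gives (a) and (c).

From now on, $|J|\ge3$.

**Step 3: passage to the Tate curve.** In (a), number the factors so that $x_1$ is unmarked. In (c), renumber the factors, exchange $x$ and $y$ if necessary, and shrink $U_n$, so that every geometric fibre has an $m$-dimensional component on which $x_1$ is nonconstant.

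Choose complex curves $(E_2,p_2),\dots,(E_n,p_n)$ for which the induction hypothesis holds, and such that the corresponding copy of $Y$ in $Y^n$ meets $U_n$. The Tate curve defines a dominant map $\operatorname{Spec}K\to Y$. Together with the chosen curves, it therefore gives a $K$-point of $U_n$.

Let $Z$ be an $m$-dimensional irreducible component of the fibre over this point. In (c), choose it so that $x_1$ is nonconstant on $Z$.

**Proof of (a).** Lemma 6 gives $\xi_1\ell_{x_1}\ne0$, so $n\ge2$.

The map $z\mapsto z'$ has finite fibres on $Z$. Indeed, fix $z'$ and a representative $\xi'$. The equations prescribe the nonzero linear form $\ell=\xi_1\ell_{x_1}$. Since $R_J$ has rank at least two, we can choose $0\ne c\in R_J\otimes K$ with $\ell(c)=0$. Then $x_1$ is one of the finitely many zeros of $\omega_c$, and $x_1$ determines $\xi_1$.

By (S), the reductions $\bar z$ include an $m$-dimensional constructible set. By Proposition 9, each solves one of the finitely many even configurations of weight at least $w-2$. Induction gives $m+w-2\le2(n-1)$, as required.

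**Proof of (b).** Suppose $n=1$. Then Lemma 7 applies with $\lambda=1$ identically. The zero map is negligible only on the empty set, so $J^{I'}=\emptyset$. Hence $w\le\mu+|J|\le4$.

If $n\ge2$, apply Proposition 9 to any point of $Z$. Its three alternatives give, respectively,
$$w\le2(n-1)+4,\qquad w-2\le2(n-1)+2,\qquad w-4\le2(n-1).$$
Here we used (2), (b) and (a) for $n-1$. In every case $w\le2n+2$.

**Proof of (c).** Lemma 8 shows that $n\ge2$ and that $z\mapsto z'$ has finite fibres on $Z$. Since $x_1$ is nonconstant, $\mu\le1$. Let $W$ be the image of $Z$, and take $W_0$ as in (S).

Suppose first that $W_0$ contains a pair. Pairs form an open subset of $\widehat{B'}$, so the reductions $\bar z$ include an $m$-dimensional set of pairs. Alternative (i) or (ii) of Proposition 9 then holds on an $m$-dimensional set. By (2) or by induction, respectively,
$$m\le2(n-1)-(w-3)\qquad\text{or}\qquad m+w-2\le2(n-1)+1.$$
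Both give $m+w\le2n+1$.

Suppose instead that $W_0$ consists of directions. The coordinate $x_1$ takes all but finitely many values on $Z$. Choose a value that it takes with $v(x_1)\notin\frac12\mathbb Z$. The corresponding fibre in $Z$ has dimension $m-1$. By (S), its reductions include an $(m-1)$-dimensional set of directions. Alternative (i) or the stronger form of (iii) holds on a set of this dimension. By (2) or by (a), respectively,
$$m-1\le2(n-1)-1-(w-3)\qquad\text{or}\qquad(m-1)+(w-2)\le2(n-1).$$
Again $m+w\le2n+1$.

This proves Theorem 1, and hence Theorem A. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** An embedding with hyperplane bundle $L$ has degree $L^g=g!\,h^0(L)$. Theorem A provides one with $h^0(L)=2g+3$. The theorem of Barth and Van de Ven excludes $h^0(L)\le2g+1$. It remains to exclude a very ample $L$ with $h^0(L)=2g+2$, of any type. We follow Iyer's argument.

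After a translation, $L$ is symmetric of characteristic zero. By [BL, Cor. 4.6.6], its spaces of even and odd sections have dimensions
$$h_\pm=g+1\pm2^{r-1},$$
where $r\ge1$ is the number of even entries in the type.

Odd sections vanish at the origin, so some even section $\sigma$ does not. The quotient of any even section by $\sigma$ has zero differential there. Since $\phi$ is unramified, $h_-\ge g$. Thus $h_-=g$ and $h_+=g+2$.

At a common zero $x$ of the odd sections, $\phi(x)=\phi(-x)$, so $2x=0$. Some even section is nonzero at $x$, so the involution acts trivially on the fibre $L_x$. The preceding argument with differentials shows that $x$ is a simple common zero. There are therefore exactly $L^g=2(g+1)!$ such points.

Let $n_\pm$ be the number of $2$-torsion points at which the involution acts on $L$ by $\pm1$. We have $n_++n_-=4^g$. The holomorphic Lefschetz formula gives $(n_+-n_-)/2^g=h_+-h_-=2$. Hence
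$$2(g+1)!\le n_+=2^{2g-1}+2^g.$$
For $g=3$ this reads $48\le40$. When $g$ increases by one, the left side is multiplied by at least five and the right side by less than four. So the inequality fails for every $g\ge3$. ∎

**Proof of Corollary C.** By Theorem A, choose $(A,L)$ very ample of type $(1,\dots,1,d_g)$. Passing to a sublattice of the period lattice gives an isogeny $f\colon A'\to A$ such that $f^*L$ has type $(d_1,\dots,d_g)$. Sections pulled back from $L$ separate tangent vectors, and separate points in different fibres of $f$.

Let $x\in A'$ and $0\ne\kappa\in\ker f$. Choose $P\in\operatorname{Pic}^0(A)$ with $f^*P$ trivial whose character on $\ker f$ is nontrivial at $\kappa$. The bundle $L\otimes P$ is a translate of $L$, so it has no base points. Take sections of $L\otimes P$ and of $L$ that are nonzero at $f(x)$. The ratio of their pullbacks separates $x$ from $x+\kappa$.

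Thus $f^*L$ is very ample. Very ampleness is an open condition and the moduli space is irreducible, so the corollary follows. ∎
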